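\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\G}{\Gamma}
\newcommand{\tG}{\tilde{\Gamma}}
\newcommand{\tV}{\tilde{V}}
\newcommand{\tE}{\tilde{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\begin{center}
\Large{\textbf{One-factorizations of vertex-transitive graphs\\ and generalized truncations}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
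\end{center}

\hrule

\begin{abstract}
We prove that a connected vertex-transitive graph of even order and sufficiently large degree $d$ decomposes into perfect matchings, unless it has blocks of imprimitivity of odd order $O(d)$ such that each vertex has a bounded number of neighbors outside its block. The bound on the degree is an absolute constant, and no expansion is assumed. In particular, the decomposition exists if the graph is edge-transitive, is vertex-primitive, or has no $4$-cycles. Generalized truncations of multiples of the Petersen graph show that the exception cannot be removed.
\end{abstract}

\hrule

\begin{quotation}
\noindent {\em \small Keywords: vertex-transitive graph, Cayley graph, $1$-factorization, truncation, discrepancy}
\end{quotation}

\section{Introduction}

Truncation is a standard source of exceptional vertex-transitive graphs. The Petersen graph has neither a Hamilton cycle nor a $1$-factorization, and both defects survive when its vertices are replaced by triangles. The symmetries of generalized truncations were studied by Alspach and Dobson \cite{AD} and by Eiben, Jajcay and \v Sparl \cite{EJS}. The latter paper recognizes truncations by their blocks of imprimitivity, from which each vertex sends out just one edge. It also shows that truncations account for most cubic vertex-transitive graphs of girth at most $5$. Here we show that, in large degree, a block structure of nearly this kind is the only possible obstruction to a $1$-factorization.

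Every connected vertex-transitive graph of even order has a perfect matching, but much less is known about partitioning its edges into perfect matchings. Stong \cite{Sto} obtained such partitions for Cayley graphs of several classes of groups, and the question for arbitrary connected Cayley graphs of even order is open. Its cubic case is the problem of Cayley snarks \cite{ALZ,NS}. The general results known to us require density, as in \cite{PR,CKLOT}, or strong expansion, as in the theorem of Ferber and Jain \cite{FJ}. A vertex-transitive graph of fixed degree need have neither property. The recent theorem of Ma and Zhao \cite{MZ} on long cycles applies to all connected vertex-transitive graphs, but it gives no exact decomposition.

Our main result is Theorem~\ref{the:main}. It provides absolute constants $C$ and $d_0$ such that a connected vertex-transitive graph of even order and degree $d\ge d_0$ has a $1$-factorization, unless it has blocks of odd order at most $Cd$ with at most $C$ outside neighbors per vertex. For Cayley graphs, the exception requires all but $C$ of the generators to lie in one subgroup of odd order. Example~\ref{ex:pet} shows that exceptions occur in arbitrarily large degree. We do not determine which of the exceptional graphs have $1$-factorizations. We also do not compute the constants, and we prove nothing about cubic graphs.

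The outline of the proof follows \cite{PR,FJ}. We remove regular bipartite subgraphs until few edges remain, and we extend those edges to perfect matchings using a reserved bipartite graph. In those papers the necessary choices are made at random. Without expansion, random choices cannot be expected to respect all cuts, so we make them with a balancing theorem. This theorem combines the Kadison--Singer theorem of Marcus, Spielman and Srivastava \cite{MSS}, in the higher rank form of \cite{Bra}, with the Koml\'os bound of Guo, Fang and Lu \cite{GFL}. Signings that meet scalar and matrix constraints simultaneously are due to Akbas and Sra \cite{AS}. We include a short proof of the version we need.

\section{Preliminaries}

Graphs are finite and simple unless they are called multigraphs. Subgraphs are spanning unless vertices are explicitly deleted. We write $X(v)$ for the neighborhood of $v$ in $X$. A {\em $1$-factorization} is a partition of the edges into perfect matchings; by K\"onig's theorem every regular bipartite graph has one. Constants in $O(\cdot)$ are absolute, those in $O_\eps(\cdot)$ depend only on $\eps$, and $a\ll b$ means that $a>0$ is sufficiently small in terms of $b$.

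The {\em energy} of a function $\varphi$ on the vertices of a multigraph $X$ is
$$E_X(\varphi)=\sum_{xy\in X}(\varphi(x)-\varphi(y))^2 .$$
Thus $E_X(S):=E_X(1_S)$ counts the edges leaving $S$. If $X$ has maximum degree $\Delta$, then $E_X(\varphi)\le 2\Delta\|\varphi\|_2^2$. A {\em form} is a positive semidefinite quadratic form, and inequalities between forms are meant for all arguments. If a form $A$ vanishes on the kernel of a form $F$, its {\em trace relative to $F$} is its trace in an $F$-orthonormal basis of the quotient by that kernel. For a linear functional $\ell$, the trace of $\ell^2$ is the least $t$ with $\ell^2\le tF$. The {\em resistance} of an edge $xy$ of $X$ is the trace of $(\varphi(x)-\varphi(y))^2$ relative to $E_X$. In a connected multigraph the resistances therefore add up to $|V(X)|-1$.

Orient the edges of $X$ arbitrarily. If $\ell^2\le tE_X$, there is a unique shortest vector $w_\ell$ with $\ell(\varphi)=\sum_{xy\in X}w_\ell(xy)(\varphi(x)-\varphi(y))$ for all $\varphi$. We call it the {\em flow} of $\ell$ in $X$. It depends linearly on $\ell$, and
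\begin{equation}\label{eq:flow}
\|w_\ell\|_2^2\le t,\qquad |\ell(1_S)|\le\|w_\ell\|_\infty E_X(S).
\end{equation}

Let $G$ be bipartite, with sides given by $\chi\colon V(G)\to\{\pm1\}$. A function $a$ on $V(G)$ is {\em $\gamma$-balanced in $G$} if
$$\Big|\sum_{v\in S}\chi(v)a(v)\Big|\le\gamma E_G(S)\quad\text{for all } S\subseteq V(G).$$
By the max-flow min-cut theorem, such an $a$ is the degree function of an edge weighting of $G$ with values in $[-\gamma,\gamma]$. If $F$ is bipartite with the same sides and $E_F\le\gamma E_G$, then $\deg_F$ is $\gamma$-balanced in $G$. By the integrality of flows, a $[0,1]$-weighting of $G$ with integer degrees can be rounded to a $\{0,1\}$-weighting with the same degrees, without changing the weights that are already integral.

The {\em double cover} $\tilde X$ of a graph $X$ on $V$ has vertex set $\tV=V\times\{\pm1\}$. Each edge $uv$ has the two {\em lifts} $(u,s)(v,-s)$, $s=\pm1$. The graph $\tilde X$ is bipartite, and swapping the signs is an automorphism. It is connected precisely when $X$ is connected and not bipartite. We write $\tE_X$ for $E_{\tilde X}$. If $X$ is bipartite, then $\tilde X$ consists of two copies of $X$. In that case, linear inequalities between the energies of subgraphs of $X$ carry over to their double covers.

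\section{A balancing theorem}

The following lemma and its proof are due to Karingula and Lovett \cite{KL}. Densities on $\RR^N\times\{0,1\}^j$ are taken with respect to the product of Lebesgue measure and counting measure.

\begin{lemma}\label{le:KL}
Let $\mu$ be a probability density on $\RR^N\times\{0,1\}^j$ with mean $m$. Suppose that $v_1,\dots,v_t\in\RR^N$ satisfy $\|\mu-\mu(\cdot+6v_i)\|_1\le 2/3$. Then there are signs $s_i$ such that $m+\sum s_iv_i$ lies in the convex hull of $\{\mu>0\}$.
\end{lemma}

\begin{proof}
We use induction on $t$, the case $t=0$ being standard. Put $v=3v_t$. Let $\mu'(x,0)$ be half the maximum, and $\mu'(x,1)$ half the minimum, of $\mu(x+v)$ and $\mu(x-v)$. Then $\mu'$ is a probability density with mean $(m,\beta)$, where $\beta\ge1/3$. Sorting pairs of numbers does not increase their $\ell^1$ distance, so $\mu'$ satisfies the hypothesis for $v_1,\dots,v_{t-1}$. Hence some point $(m+\sum_{i<t}s_iv_i,\beta)$ is a convex combination of points of $\{\mu'>0\}$.

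Replace each point $(x,0)$ in this combination by one of $x\pm v$ at which $\mu$ is positive. This moves the combination by $\alpha v$, where $|\alpha|\le2/3$. For a point $(x,1)$ both choices are available, so these points can supply any further displacement $\alpha'v$ with $|\alpha'|\le1/3$. We can therefore make the total displacement equal to $v/3$ or $-v/3$.
\end{proof}

The use of determinantal weights in the next proof is an idea from \cite{AS}, and the final rounding step goes back to \cite{LSV}.

\begin{theorem}\label{the:bal}
Consider finitely many independent random variables, each with finitely many values. Suppose that the $i$th variable determines a form $A_i$ and a vector $w_i$. Assume that $\sum\EE A_i\le F$, that $A_i$ always has trace at most $\eta\le1$ relative to $F$, and that always $\|w_i\|_2\le a$. Then for some values of the variables,
$$\Big|\sum(A_i-\EE A_i)\Big|\le O(\sqrt\eta)\,F\quad\text{and}\quad\Big\|\sum(w_i-\EE w_i)\Big\|_\infty=O(a).$$
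\end{theorem}

\begin{proof}
We may regard the forms as matrices, with $F=I$. First let $A_i,A_i'$ be fixed forms of trace at most $\eta$, with $\sum(A_i+A_i')\le\sigma I$ and $\sigma\ge1$. Let $w_i$ be fixed vectors with $\|w_i\|_2\le a$. We claim that there are signs $s_i$ with
\begin{equation}\label{eq:signs}
\Big\|\sum s_iA_i\Big\|,\ \Big\|\sum s_iA_i'\Big\|=O(\sqrt{\eta\sigma}),\qquad \Big\|\sum s_iw_i\Big\|_\infty=O(a).
\end{equation}

Put $b=50$, $\delta=b\sqrt{\eta\sigma}$ and $W(u)=\delta I+\sum u_iA_i$. On the convex set where $W$ is positive definite, take the density $\nu(u)$ proportional to $e^{-\|u\|_2^2/2b^2}(\det W)^4$, and write $R=W^{-1}$. For the functions $K$ used below, the factor $(\det W)^4$ makes all boundary terms vanish, so integration by parts gives
$$\EE[u_iK]=b^2\,\EE\big[\partial_iK+4\tr(RA_i)K\big].$$
Take $K=RA_iR$ and sum over $i$. Since $A_iRA_i\le\tr(RA_i)A_i$, we obtain
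$$\EE R-\delta\,\EE R^2=b^2\sum_i\EE\big[4\tr(RA_i)RA_iR-2RA_iRA_iR\big]\ge0 .$$
Together with $(\EE R)^2\le\EE R^2$, this gives $\EE R\le\delta^{-1}I$ and $\EE R^2\le\delta^{-2}I$. Taking $K=1$ now yields $\EE u_i\le4b^2\eta/\delta$, and hence $\EE W\le5\delta I$. Moreover,
$$\EE(\partial_i\log\nu)^2=-\EE\,\partial_i^2\log\nu=b^{-2}+4\,\EE\tr(RA_iRA_i)\le b^{-2}+4\tr(A_i^2\,\EE R^2)\le5b^{-2}.$$

Define $\nu'$ in the same way from the $A_i'$. Let $\nu''(y)$ be proportional to $\prod_j\cos^2(\pi y_j/2ab)$ on the cube $\|y\|_\infty<ab$. Its mean is zero, and $\EE(\partial_{w_i}\log\nu'')^2\le\pi^2b^{-2}$. Let $\mu=\nu\times\nu\times\nu'\times\nu'\times\nu''$ and $v_i=(e_i,-e_i,e_i,-e_i,w_i)$, where the $e_i$ are the standard basis vectors. Then $\EE(\partial_{v_i}\log\mu)^2\le30b^{-2}$, and so
$$\|\mu-\mu(\cdot+6v_i)\|_1\le6\|\partial_{v_i}\mu\|_1\le6\sqrt{30}/b\le2/3 .$$
Lemma~\ref{le:KL} gives signs for which both $\EE W\pm\sum s_iA_i$ are positive definite. The same holds for the $A_i'$, and $\sum s_iw_i$ lies in the cube. This proves (\ref{eq:signs}).

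We now deduce the theorem. Multiplying $F$ by a constant, we may assume that $\eta$ is small. By approximation, we may assume that each variable is uniform on a list of $2^J$ values. When the lists have length $2^j$, pair up the entries of each list and retain one entry from each pair. Make these choices by (\ref{eq:signs}), with $\sigma=2^{j+1}$ and with the differences of the paired vectors. As long as the mean of $\sum A_i$ is at most $2I$, this step changes that mean by $O(2^{-j/2}\sqrt\eta)$. It changes the mean of $\sum w_i$ by $O(2^{-j}a)$. The errors are summable, so the bound $2I$ persists, and after $J$ steps we have the required values.
\end{proof}

By taking direct sums, we can apply the theorem to several families of forms, each with its own $F$, and to several families of vectors at once.

\begin{lemma}\label{le:sample}
For each $\gamma>0$ there is $c>0$ with the following property. Let $G_1,\dots,G_m$ be bipartite graphs, which may share edges, and let $p_1,\dots,p_m>0$ have sum at most $1$. Suppose that all resistances in $G_i$ are at most $cp_i$. Then there are pairwise edge-disjoint subgraphs $H_i\subseteq G_i$ such that
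$$|E_{H_i}-p_iE_{G_i}|\le\gamma p_iE_{G_i},$$
and $\deg_{H_i}-p_i\deg_{G_i}$ is $\gamma p_i$-balanced in $G_i$. If $\sum p_i\le1/2$ and the edges are grouped into disjoint pairs, we may also require that at most one edge of each pair is used.
\end{lemma}

\begin{proof}
Assign each edge to at most one of the graphs containing it, choosing $G_i$ with probability $p_i$. Do this independently for different edges, or, in the last case, for different pairs, using at most one edge per pair. For an edge $e=xy$ assigned to $G_i$, with $x$ on the positive side, put $\ell_e(\varphi)=\varphi(x)-\varphi(y)$. The form $\ell_e^2$ has trace at most $c$ relative to $p_iE_{G_i}$. Theorem~\ref{the:bal} therefore gives subgraphs $H_i^0$ with $|E_{H_i^0}-p_iE_{G_i}|\le O(\sqrt c)\,p_iE_{G_i}$.

Apply the theorem again, now also attaching to $e$ the flow of $\ell_e$ in $H_i^0$. This flow has norm $O(\sqrt c)$. Since $\sum_{e\in H_i}\ell_e(1_S)=\sum_{v\in S}\chi(v)\deg_{H_i}(v)$, the balance condition follows from (\ref{eq:flow}).
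\end{proof}

\begin{corollary}\label{cor:sub}
For each $\gamma\in(0,1/10]$ there is $c>0$ with the following property. Let $G$ be bipartite with all resistances at most $c$, and let $\gamma\le p\le1-\gamma$. Let $a$ be an integer-valued function such that $a-p\deg_G$ is $(\gamma/10)$-balanced in $G$. Then $G$ has a subgraph $N$ with $\deg_N=a$ and $|E_N-pE_G|\le\gamma E_G$. If $p\le1/3$ and the edges are grouped into pairs, $N$ can be chosen with at most one edge from each pair.
\end{corollary}

\begin{proof}
Use Lemma~\ref{le:sample} with $G_1=G_2=G$, $p_1=p-\gamma/2$, $p_2=\gamma$ and error parameter $\gamma/20$. The function $a-\deg_{H_1}-\frac12\deg_{H_2}$ is $(\gamma/5)$-balanced in $G$, and hence $\frac12$-balanced in $H_2$. So there is a weighting with degrees $a$ that equals $1$ on $H_1$, lies in $[0,1]$ on $H_2$, and vanishes elsewhere. Rounding it gives $H_1\subseteq N\subseteq H_1\cup H_2$.
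\end{proof}

\section{Factorizations of light graphs}

Let $\G$ be a $d$-regular graph on $V$, and write $\cE=\tE_\G$. We call $\G$ {\em $\rho$-light} if $d\ge1/\rho$, the graph $\tG$ is connected, and there are a stochastic matrix $P$ on $\tV$ and numbers $\lambda(xy)$, for $xy\in\tG$, such that
\begin{itemize}
\item[(L1)] $\sum_{x,y}P(x,y)(\psi(x)-\psi(y))^2\le10\,\cE(\psi)/d$ for all $\psi$;
\item[(L2)] $(P\psi(x)-P\psi(y))^2\le\lambda(xy)\,\cE(\psi)/d$ for all $\psi$ and all $xy\in\tG$;
\item[(L3)] $\lambda(xy)\le\rho$ for all $xy\in\tG$, and $\sum_{y\in\tG(x)}\lambda(xy)\le10$ for all $x$.
\end{itemize}
This section proves the following result, which needs no symmetry.

\begin{theorem}\label{the:light}
There is $\rho_*>0$ such that every $\rho_*$-light graph of even order has a $1$-factorization.
\end{theorem}

For the rest of the section, $\G$ is $\rho$-light and of even order, with $\rho$ as small as we need. Put $\psi^\circ=\psi-P\psi$. By (L1),
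\begin{equation}\label{eq:rough}
\|\psi^\circ\|_2^2\le10\,\cE(\psi)/d,\quad\text{and}\quad\|\psi^\circ\|_1\le10\,\cE(\psi)/d\ \text{ if $\psi$ is $\{0,1\}$-valued.}
\end{equation}
Writing $\psi=P\psi+\psi^\circ$, we see that $\cE(P\psi)=O(\cE(\psi))$ and that all resistances in $\tG$ are $O(1/d)$. In the same way, for a subgraph $Z\subseteq\G$ of maximum degree at most $\delta d$,
\begin{equation}\label{eq:unsmooth}
\tE_Z(P\psi)\le\delta\,\cE(\psi)\ \text{ for all }\psi\quad\Longrightarrow\quad\tE_Z\le O(\delta)\,\cE .
\end{equation}

\subsection{Thin sets and pairs}

A set $U\subseteq\tV$ is {\em $\delta$-thin} if every vertex of $\tG$ has at most $\delta d$ neighbors in $U$, and
$$\sum_{x\in U}\sum_{y\in\tG(x)}(P\psi(x)-P\psi(y))^2\le\delta\,\cE(\psi)\quad\text{for all }\psi .$$

\begin{lemma}\label{le:thin}
Let $U$ be $\delta$-thin. Suppose that each $x\in U$ has a set $N_x$ of at least $\eps d$ neighbors such that either $\psi(x)$ is the mean of $\psi$ on $N_x$, or $\psi$ is $\{0,1\}$-valued on $N_x$ and $\psi(x)$ is a majority value there. Then both $d\sum_{x\in U}\psi^\circ(x)^2$ and the energy of $\psi$ on the edges meeting $U$ are $O(\delta/\eps)\,\cE(\psi)$.
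\end{lemma}

\begin{proof}
In either case, $\sum_{y\in N_x}(\psi(y)-\psi(x))^2\le2\sum_{y\in N_x}(\psi(y)-t)^2$ for every real $t$. Taking $t=P\psi(x)$ gives
$$\eps d\,\psi^\circ(x)^2\le6\sum_{y\in N_x}(\psi(y)-P\psi(x))^2\le12\sum_{y\in\tG(x)}\Big(\psi^\circ(y)^2+(P\psi(y)-P\psi(x))^2\Big).$$
Summing over $U$ and using (\ref{eq:rough}) proves the first bound. The second follows from
$$(\psi(x)-\psi(y))^2\le3\psi^\circ(x)^2+3\psi^\circ(y)^2+3(P\psi(x)-P\psi(y))^2 .\qedhere$$
\end{proof}

\begin{lemma}\label{le:M}
There are a subgraph $H\subseteq\tG$ with $\cE/d\le E_H\le O(\cE/d)$ and a perfect matching $M$ of $\G$ with $\tE_M\le O(\cE/d)$.
\end{lemma}

\begin{proof}
Let $K\ge900$ be a large absolute constant. Apply Lemma~\ref{le:sample} to $\tG$ with $p_1=K/d$ and $\gamma=1/10$. The resulting graph $H$ has the required energy, and $K-\deg_H$ is $\frac12$-balanced in $H$. So $H$ has a weighting with values in $[1/2K,2/K]$ and all degrees $1$. Give each edge of $\G$ the mean weight of its two lifts, counting $0$ for a lift outside $H$. All degrees are again $1$.

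Suppose that $2\le|S|\le|V|/2$ and that the edges leaving $S$ have total weight less than $1$. The indicator $\psi$ of $S\times\{\pm1\}$ then has $\cE(\psi)\le5d$. By (\ref{eq:rough}), we have $|\psi^\circ|\ge1/3$ at no more than $450$ vertices. If $|S|>225$, then $P\psi$ takes a value above $2/3$ and a value below $1/3$. It changes by at most $\sqrt{5\rho}$ along an edge, and $\tG$ is connected. Hence it lies in $[1/3,2/3]$ at more than $450$ vertices, which is impossible. Thus $|S|\le225$. But then the weight leaving $S$ is at least $|S|(1-450/K)\ge1$, a contradiction.

By Edmonds' description of the perfect matching polytope \cite{Edm}, the support of our weighting contains a perfect matching $M$. The graph $\tilde M$ lies in the union of $H$ and its image under the sign swap, which gives the bound on $\tE_M$.
\end{proof}

We fix $H$ and $M$, and we call the edges of $M$ {\em pairs}. A coloring of the pairs also colors the vertices of $\G$.

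\begin{lemma}\label{le:color}
For each $\zeta>0$ there is an integer $r$ with the following property. If $\rho\ll\zeta$, the pairs can be colored with $r$ colors so that the graph $Z$ of monochromatic edges of $\G$ satisfies $\tE_Z\le\zeta\cE$.
\end{lemma}

\begin{proof}
Let $L$ be a large integer, and let $F$ be the multigraph obtained by contracting the pairs. A $q$-coloring of $F$ with the fewest monochromatic edges has at most $2d/q$ of them at each vertex. Let $c_0$ be such a coloring for $q=L$. Using $q=\lceil d/L\rceil$ instead, split the edges of $F$ into a properly $q$-colored graph $F_1$ and a graph $F_2$ of maximum degree at most $2L$. Both $F_1$ and $F_2$ have proper colorings with $O(d/L)$ classes.

For $i=1,2$ we construct an $L$-coloring $c_i$, treating the classes of the proper coloring of $F_i$ one at a time. Each pair in the current class receives a uniformly random color. Attach to it the form giving the energy of $P\psi$ on the lifts of its $F_i$-edges to earlier pairs of the same color. By (L2) and (L3), this form has trace at most $40/d$ relative to $\cE$. Let $S$ be the sum of the means of these forms over the class. Apply Theorem~\ref{the:bal} with reference form $S+C'\cE/d$, where $C'$ is a large absolute constant. It gives colors for which the forms add up to at most $2S+C'\cE/d$.

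The forms $S$ of all the classes add up to at most $\cE(P\psi)/L$. Hence the energy of $P\psi$ on the lifts of the $c_i$-monochromatic edges of $F_i$ is $O(\cE(\psi)/L)$. Now use the coloring $(c_0,c_1,c_2)$, which has $r=L^3$ colors. The edges of $Z-M$ have maximum degree at most $2d/L$. So (\ref{eq:unsmooth}) and Lemma~\ref{le:M} give $\tE_Z\le O(1/L)\cE$.
\end{proof}

\subsection{Bisections}

For $\chi\colon V\to\{\pm1\}$ put $V_\chi=\{(v,\chi(v))\colon v\in V\}$, and identify this set with $V$. Under this identification, $\tG$ induces on $V_\chi$ the graph of those edges whose ends have different signs. An {\em extension} of $\varphi\colon V\to\RR$ is a function on $\tV$ that agrees with $\varphi$ on $V_\chi$.

\begin{proposition}\label{pro:bis}
Let $\eps,\xi>0$ and $\rho\ll\eps,\xi$. Let $Y$ be a $k$-regular subgraph of $\G$ with $\tE_Y\ge\eps\cE$. Then there is $\chi\colon V\to\{\pm1\}$ such that the graph $G$ of edges of $Y$ with ends of different signs has the following properties.
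\begin{itemize}
\item[(a)] Every $\varphi\colon V\to\RR$ has an extension $\psi$ with $\cE(\psi)=O_\eps(E_G(\varphi))$. In particular, all resistances in $G$ are $O_\eps(1/d)$.
\item[(b)] The function $k/2-\deg_G$ is $\xi$-balanced in $G$.
\item[(c)] For all $\psi$ we have $\tE_G(P\psi)\ge\frac12\tE_Y(P\psi)-\xi\,\cE(\psi)$.
\end{itemize}
\end{proposition}

\begin{proof}
Note that $k\ge\eps d$. Choose $\delta\ll\eps$ and $\zeta\ll\eps,\xi$. Take $r$ and $Z$ from Lemma~\ref{le:color}, and put $Y'=Y-Z$.

We choose $\chi$ in two stages, always giving opposite values to the two vertices of a pair. In the first stage, each pair receives each of its two sign patterns with probability $\delta/2$, and otherwise receives the value $0$. Let $T$ be the set of vertices that now have a sign, and put $\tilde T=T\times\{\pm1\}$. In the second stage, each remaining pair receives a uniformly random sign pattern.

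Given $\psi$, write $f=P\psi$ and $f(v,s)=f_0(v)+sf_1(v)$. Let $uv$ be an edge of $\G$. The numbers $f_0(u)-f_0(v)$ and $f_1(u)+f_1(v)$ are half the sum and half the difference of the increments of $f$ along the two lifts of $uv$. Their squares are therefore at most $\rho\,\cE(\psi)/d$. In both stages we control three quantities:
\begin{itemize}
\item[(i)] the vector $D/d$, where $D(v)=\sum_{u\in Y(v)}\chi(u)$;
\item[(ii)] the flow in $H$ of the functional
$$\ell(\psi)=\frac1d\sum_u\chi(u)\sum_{v\in Y(u)}f_0(v)+\frac1d\sum_{uv\in Y'}\chi(u)\chi(v)\big(f_1(u)+f_1(v)\big);$$
\item[(iii)] the energy of $P\psi$ on $\tilde Y'$, with the lifts of $uv$ weighted by $(1-\chi(u)\chi(v))/2$.
\end{itemize}
In the first stage we also control
\begin{itemize}
\item[(iv)] the numbers, divided by $d$, of $\G$-neighbors of each vertex in $T$, and of its $Y$-neighbors in $T$ of each sign;
\item[(v)] the form $\sum_{x\in\tilde T}\sum_{y\in\tG(x)}(P\psi(x)-P\psi(y))^2$.
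\end{itemize}

Each quantity is a sum of terms attached to pairs or to edges of $Y'$. For the forms, the terms involving a given pair have total trace $O(\rho)$ relative to $\cE$. For the vectors, they have total norm $O(\sqrt\rho)$. To see this for the first sum in (ii), note that the term of a pair is $\pm1/d$ times a sum of $k$ differences of $f_0$ along walks of length $3$.

In each stage, fix the values one color class at a time. No edge of $Y'$ has both ends in one class. So the conditional mean of each quantity after such a step is a constant plus independent contributions from the pairs of that class, and Theorem~\ref{the:bal} applies. Consequently, each stage can be carried out with every vector within $\tau$ of its mean in each coordinate, and every form within $\tau\cE$ of its mean, where $\tau=O_\eps(r\sqrt\rho)$. We may assume that $\tau$ is as small as we wish.

After the first stage, $\tilde T$ is $O(\delta)$-thin. Moreover, each $x\in\tV$ has at least $\delta\eps d/4$ neighbors in $\tilde Y$ that lie in $T_\chi=\{(v,\chi(v))\colon v\in T\}$. Let $\Pi\psi(x)$ be the mean of $\psi$ over these neighbors. Then $\|\Pi\psi-\psi\|_2^2=O_\eps(\cE(\psi)/d)$, and so $\cE(\Pi\psi)=O_\eps(\cE(\psi))$. By (\ref{eq:rough}), (L2) and (L3), we also have $(\Pi\psi(x)-P\psi(x))^2=O_\eps(\rho)\,\cE(\psi)/d$. Let $X=\tilde Y'-\tilde T$. These bounds allow us to control one more form in the second stage, namely
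\begin{itemize}
\item[(vi)] the energy of $\Pi\psi$ on the edges of $X$ with both ends in $V_\chi$. Its mean is $\frac14E_X(\Pi\psi)$.
\end{itemize}

The quantities (i)--(iii) are affine in the value of each pair, so their means in the second stage equal their values after the first. Hence, in the end,
\begin{equation}\label{eq:small}
\|D\|_\infty\le2\tau d,\qquad|\ell(\psi)|=O(\tau)\,\cE(\psi)/d\ \text{ for $\{0,1\}$-valued }\psi,
\end{equation}
where the second bound uses (\ref{eq:flow}). Also, (iii) is within $2\tau\cE$ of $\frac12\tE_{Y'}(P\psi)$, which proves (c).

\medskip\noindent{\bf Proof of (a).} Given $\varphi$, put $g=\Pi\varphi$. This is defined because $\Pi$ only uses values on $T_\chi$. Let $h=g$ outside $\tilde T$. For $x\in\tilde T$, let $h(x)$ be the mean of $g$ over the $\tilde Y$-neighbors of $x$ outside $\tilde T$. Let $\psi$ equal $\varphi$ on $V_\chi$ and $h$ elsewhere. Then $\Pi\psi=g$.

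For $x\in V_\chi$, the value $g(x)$ is the mean of $\varphi$ over at least $\delta\eps d/4$ of the $G$-neighbors of $x$. Therefore
\begin{equation}\label{eq:close}
d\sum_{x\in V_\chi}(\varphi(x)-g(x))^2=O_\eps(E_G(\varphi)).
\end{equation}
By (\ref{eq:small}), each $x\in T_\chi$ has at least $\eps d/4$ neighbors $y$ in $G$ outside $T_\chi$. For each of them,
$$\varphi(x)-h(x)=(\varphi(x)-\varphi(y))+(\varphi(y)-g(y))+(h(y)-h(x)).$$
Square this, average over $y$, and use (\ref{eq:close}). We get $d\|\psi-h\|_2^2=O_\eps(E_G(\varphi)+\cE(h))$, and so
$$\cE(\psi)=O_\eps(E_G(\varphi)+\cE(h)).$$
Next, Lemma~\ref{le:thin} gives
$$\eps\,\cE(h)\le\tE_Y(h)\le E_X(g)+\big(\zeta+O(\delta/\eps)\big)\cE(h),$$
whence $\cE(h)\le(2/\eps)E_X(g)$. Finally, (vi) and (\ref{eq:close}) give $E_X(g)\le O_\eps(E_G(\varphi))+4\tau\,\cE(\psi)$. Since $\tau\ll\eps$, these three estimates prove (a).

\medskip\noindent{\bf Proof of (b).} Apply (a) to $\varphi=1_S$, and round the extension to the nearer of $0$ and $1$. Each vertex outside $V_\chi$ has at least $\eps d/4$ neighbors in $V_\chi$, where the values are already $0$ or $1$. So the rounding has squared norm $O_\eps(E_G(S)/d)$. We obtain a $\{0,1\}$-valued extension $\psi$ with $\cE(\psi)=O_\eps(E_G(S))$. Now
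$$2\sum_{v\in S}\chi(v)\big(k/2-\deg_G(v)\big)=\sum_{v\in V}D(v)\,\psi(v,\chi(v)).$$
By (\ref{eq:rough}) and (\ref{eq:small}), replacing $\psi$ by $f=P\psi$ changes the right side by $O(\tau)\cE(\psi)$. After this replacement, it equals
$$d\,\ell(\psi)+\sum_{uv\in Y\cap Z}\chi(u)\chi(v)\big(f_1(u)+f_1(v)\big).$$
The first term is $O(\tau)\cE(\psi)$. Applying $\tE_Z\le\zeta\cE$ to the level sets of $f$, we bound the absolute value of the second by
$$\sum_{xy\in\tilde Z}|f(x)-f(y)|\le\zeta\sum_{xy\in\tG}|f(x)-f(y)|\le\zeta\big(\cE(\psi)+d\|\psi^\circ\|_1\big)=O(\zeta)\cE(\psi).$$
The total is $O_\eps(\tau+\zeta)E_G(S)$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{the:light}}

Choose large absolute constants $L$ and $K$. Then choose $j$ so that $\alpha=0.6^j\ll1/L,1/K$. Put $\gamma=2^{-j}/40$, and take $\xi\ll\gamma$ and $\rho\ll\xi$.

\medskip\noindent{\bf Step 1:} {\em Removing bipartite graphs.}
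Let $Y$ and $G$ be as in Proposition~\ref{pro:bis}. Apply Corollary~\ref{cor:sub} to $G$, with parameter $\gamma/4$, with the constant function $a=\lfloor(1-\gamma)k/2\rfloor$, and with $p=2a/k$. We obtain a regular bipartite graph $B\subseteq G$ with
\begin{equation}\label{eq:B}
(\gamma/2)E_G\le E_{G-B}\le2\gamma E_G .
\end{equation}
The graph $Y-B$ is regular, of degree between $k/2$ and $0.6k$. By (\ref{eq:B}) and (c), it satisfies
$$\tE_{Y-B}\ge(\gamma/2)\tE_Y,\qquad\tE_{Y-B}(P\psi)\le0.6\,\tE_Y(P\psi)+\xi\,\cE(\psi).$$
We can therefore perform this operation $j$ times, starting with $Y=\G$. The remaining graph $R$ is regular, of degree $d_R$ with $2^{-j}d\le d_R\le\alpha d$. By (\ref{eq:unsmooth}), it satisfies $\tE_R\le O(\alpha)\cE$.

From now on, $\chi$, $G$ and $B$ refer to the first operation. The other removed graphs have $1$-factorizations, so it suffices to find one for $B\cup R$. The degree $\kappa$ of $B$ lies between $d/3$ and $d/2$. The first operation had $\eps=1$, so, with an absolute constant,
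\begin{equation}\label{eq:ext}
\text{every $\varphi$ has an extension $\psi$ with }\cE(\psi)=O(E_B(\varphi)).
\end{equation}
Let $I$ consist of the edges of $R$ whose ends have the same sign. We will cover $I$ by edge-disjoint perfect matchings of $B\cup I$. What then remains of $B\cup R$ is regular and bipartite.

\medskip\noindent{\bf Step 2:} {\em Pairing the edges of $I$.}
Since $R-I\subseteq G-B$, we have $E_{R-I}\le4\gamma E_B$. So $\deg_I-d_R=-\deg_{R-I}$ is $4\gamma$-balanced in $B$. Apply Corollary~\ref{cor:sub} with parameter $2^{-j}$ and $p=d_R/\kappa$. It gives $N\subseteq B$ with $\deg_N=\deg_I$ and $\tE_N\le O(\alpha)\cE$.

At each vertex, fix a bijection between its $N$-edges and its $I$-edges. Every edge of $N$ then links a positive edge of $I$ with a negative one, and these links form a $2$-regular bipartite multigraph on the edges of $I$. A perfect matching in it partitions $I$ into {\em units} $\{uv,v'u'\}$. Here $\chi(u)=\chi(v)=1$ and $\chi(u')=\chi(v')=-1$, and $vv'$ is an edge of $N$ belonging to no other unit.

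For a unit $t$, let $\Phi_t(\psi)$ be the energy of $P\psi$ on the lifts of the path $uvv'u'$, plus
$$\frac1d\sum_x\sum_{y\in\tG(x)}(P\psi(x)-P\psi(y))^2,$$
where $x$ runs over the four vertices of $t$ in $V_\chi$. Each $\Phi_t$ has trace at most $10\rho$ relative to $\cE/d$, and $\sum_t\Phi_t\le O(\alpha)\cE$.

\medskip\noindent{\bf Step 3:} {\em Splitting the units into thin matchings.}
Distribute the units uniformly among $\lceil\alpha d\rceil$ groups. Apply Theorem~\ref{the:bal} to the forms $\Phi_t$ and to the indicator vectors of the vertex sets of the units. We obtain groups in which $\sum\Phi_t\le O(\cE/d)$ and each vertex belongs to $O(1)$ units. Split each group into $O(1)$ families of pairwise vertex-disjoint units.

Now distribute each family uniformly among $L$ classes, and apply Theorem~\ref{the:bal} again. This time the vector of a unit records, for each vertex, its number of neighbors in the unit divided by $d$. This vector has norm at most $4/\sqrt d$. We obtain $m=O(L\alpha d)$ classes in total. With $\delta=O(1/L)$, each class has $\sum\Phi_t\le\delta\cE/d$, and each vertex has at most $\delta d$ neighbors in its vertex set. So the vertex set $U_i$ of the $i$th class is $\delta$-thin as a subset of $V_\chi$.

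\medskip\noindent{\bf Step 4:} {\em The graphs $G_i=B-U_i$.}
Let $\varphi$ be a function on $V\setminus U_i$. Define it at each $x\in U_i$ as its mean over $B(x)\setminus U_i$, or as a majority value there if $\varphi$ is $\{0,1\}$-valued. Let $\psi$ be given by (\ref{eq:ext}). By Lemma~\ref{le:thin}, the edges of $B$ meeting $U_i$ contribute $O(\delta)\cE(\psi)\le\frac12E_B(\varphi)$ to the energy of $\varphi$. Hence $\cE(\psi)=O(E_{G_i}(\varphi))$, and all resistances in $G_i$ are $O(1/d)$.

Suppose that $\varphi=1_S$ on $V\setminus U_i$. Writing each edge of $B$ with its positive end first, we have
$$\sum_{v\in S}\chi(v)\big(\kappa-\deg_{G_i}(v)\big)=\sum_{xy\in B,\ xy\text{ meets }U_i}(\varphi(x)-\varphi(y))-\kappa\sum_{x\in U_i}\chi(x)\varphi(x).$$
The first sum on the right is $O(\delta)\cE(\psi)$. A unit $t$ contributes $(\varphi(u)-\varphi(u'))+(\varphi(v)-\varphi(v'))$ to the second sum. Each of these differences has absolute value equal to its square, and its two vertices are joined in $\tG$ by a lift of a subpath of $uvv'u'$. So the contribution is $O\big(\Phi_t(\psi)+\sum_{x\in t}\psi^\circ(x)^2\big)$. By Step 3 and Lemma~\ref{le:thin}, the second sum is $O(\delta)\cE(\psi)/d$. Thus $\kappa-\deg_{G_i}$ is $O(\delta)$-balanced in $G_i$.

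\medskip\noindent{\bf Step 5:} {\em Completing the matchings.}
Apply Lemma~\ref{le:sample} to $G_1,\dots,G_m$, with $p_i=K/\kappa$ and error parameter $1/10$. Its hypotheses hold because $K$ is large and $mK/\kappa=O(LK\alpha)\le1$. We obtain edge-disjoint graphs $H_i\subseteq G_i$. By Step 4, the function $K-\deg_{H_i}$ is $\frac12$-balanced in $H_i$. So $H_i$ has a positive weighting with all degrees $K$, and hence a perfect matching. Together with the $I$-edges of the $i$th class, this is a perfect matching of $\G$. These $m$ matchings are edge-disjoint and cover $I$, which completes the proof. \qed

\section{Vertex-transitive graphs of large degree}

We now show that a vertex-transitive graph can fail to be light only because it has small blocks. For a $k$-regular graph $X$, let $P_X$ be the transition matrix of its simple random walk. Let $\lambda_X(xy)$ be the trace of $(P_X\psi(x)-P_X\psi(y))^2$ relative to $E_X/k$. Note that $\sum_{x,y}P_X(x,y)(\psi(x)-\psi(y))^2=2E_X(\psi)/k$.

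\begin{lemma}\label{le:VT}
Let $X$ be a connected vertex-transitive graph of degree $k$. Then for each vertex $x$ we have $\sum_{y\in X(x)}\lambda_X(xy)\le2$. Moreover, for each $\rho\in(0,1)$ there are $b>0$ and $C(\rho)$, independent of $X$, with the following property. If $k\ge2C(\rho)$ and some edge has $\lambda_X>\rho$, then the edges with $\lambda_X\le b^2$ form a disconnected graph of degree at least $k-C(\rho)$, whose components have order at most $C(\rho)k$.
\end{lemma}

\begin{proof}
Let $n=|V(X)|$. The sum of $\lambda_X$ over all edges is $k$ times the sum of the squares of the eigenvalues of $P_X$ other than $1$. It is therefore at most $k\tr P_X^2=n$, and the first claim follows by transitivity.

The functionals vanishing on constants form a Euclidean space, with the norm dual to $E_X/k$. Put $v_{xy}(\psi)=P_X\psi(x)-P_X\psi(y)$ for any two vertices $x,y$. Then $\|v_{xy}\|$ is an invariant pseudometric on the vertices, equal to $\sqrt{\lambda_X}$ on edges. Since $E_X(P_X\psi)\le E_X(\psi)$, every unit vector $w$ satisfies
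$$\sum_{xy\in X}\langle w,v_{xy}\rangle^2\le k .$$

Let $a=\sqrt\rho/8$, and let $\beta$ be the number of vertices in a closed ball of radius $a$. Take a maximal family of disjoint such balls, and let $W$ be spanned by the vectors $v_{xy}$ between their centers. Then $\dim W\le n/\beta$, and every $v_{xy}$ lies within $4a$ of $W$. The orbit of an edge with $\lambda_X>\rho$ has at least $n/2$ edges. The vector of each of them has a projection to $W$ of length at least $\sqrt\rho/2$. Summing the displayed inequality over an orthonormal basis of $W$ gives $n\rho/8\le kn/\beta$, that is, $\beta\le8k/\rho$.

Put $b=a\rho/200$ and $C(\rho)=\max\{2/b^2,8/\rho\}$. Call an edge short if $\lambda_X\le b^2$. Each vertex is on at most $2/b^2$ other edges, so balls of radius $b$ have at least $k/2$ vertices. Suppose that a path of short edges leads from $x$ to a vertex at distance more than $a/2$ from $x$. For each integer $i$ with $0\le i\le25/\rho$, the path has a vertex whose distance from $x$ lies in $[4ib,(4i+1)b]$. The balls of radius $b$ around these vertices are disjoint and lie within distance $a$ of $x$. Thus $\beta>12k/\rho$, a contradiction. Hence each component of short edges lies in a ball of radius $a/2$. It therefore has order at most $\beta$, and it cannot contain both ends of an edge with $\lambda_X>\rho$.
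\end{proof}

\begin{theorem}\label{the:main}
There are constants $C$ and $d_0$ with the following property. Let $\G$ be a connected vertex-transitive graph of even order and degree $d\ge d_0$. If $\G$ has no $1$-factorization, then $\Aut(\G)$ has a system of blocks of imprimitivity of odd order at most $Cd$, such that each vertex has at most $C$ neighbors outside its block.
\end{theorem}

\begin{proof}
The graph $\G$ is not bipartite, so $\tG$ is connected. We construct $\Aut(\G)$-invariant subgraphs $\G=\G_1\supseteq\G_2\supseteq\cdots$. Put $\rho_1=\rho_*$ and $C_1=C(\rho_1)$. For $i\ge2$, put $h_i=\sum_{l<i}C(\rho_l)$ and choose $\rho_i\ll\rho_*,1/h_i$.

Stop at step $i$ if all edges of $X=\tG_i$ have $\lambda_X\le\rho_i$. Otherwise, apply Lemma~\ref{le:VT} to the components of $X$. The short edges are invariant under $\Aut(\G)$ and under the sign swap, so they form the double cover of an invariant subgraph $\G_{i+1}$. The components of $\tG_2$ have order at most $C_1d$. Each further step at least halves this order, and the order stays above the degree, which is at least $d-h_i$. So if $d_0$ is large, the process stops after a bounded number of steps, with degree at least $d/2$. If it stops at $i=1$, then $\G$ is $\rho_*$-light, contrary to Theorem~\ref{the:light}.

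Suppose, then, that it stops at some $i\ge2$. Write $\Upsilon=\G_i$, $F=\G-\Upsilon$ and $h=h_i$. Let $k$ be the degree of $\Upsilon$, and let $P=P_{\tilde\Upsilon}$. The components of $\Upsilon$ are blocks of order at most $C_1d$, and $F$ has degree at most $h$, which is bounded by an absolute constant. It remains to show that $\G$ has a $1$-factorization if these blocks have even order.

Put $p=\min\{\rho_*,1/h\}/100$ and $a=\lfloor pk/2\rfloor$. All resistances in $\tilde\Upsilon$ are $O(1/d)$, as in Section~4. Apply Corollary~\ref{cor:sub} to $\tilde\Upsilon$, with density $a/k$ and parameter $p/20$, grouping the two lifts of each edge together. The resulting $a$-regular graph projects to a $2a$-regular graph $R\subseteq\Upsilon$ with
$$(p/2)\tE_\Upsilon\le\tE_R\le2p\,\tE_\Upsilon .$$
In particular, $\tE_{\Upsilon-R}\ge\frac12\tE_\Upsilon$. So on each block, $\Upsilon-R$ is either bipartite or $\rho_*$-light, with the matrix $P$ and the numbers $2\lambda_{\tilde\Upsilon}$. As the blocks have even order, $\Upsilon-R$ has a $1$-factorization.

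We finish by showing that $\G'=R\cup F$ is $\rho_*$-light, again with the matrix $P$. Let $d'\le2pk$ be its degree, and put $\cE'=\tE_{\G'}$. Its double cover is connected, since $\cE'\ge(p/2)\tE_\G$. Moreover, $\tE_\Upsilon/k\le4\cE'/d'$. This gives (L1), and allows us to take $\lambda=4\lambda_{\tilde\Upsilon}$ on the lifts of $R$. It now suffices to verify (L2) with $\lambda=100p$ on the lifts of $F$.

Given $\psi$, choose one vertex in each component $X$ of $\tilde\Upsilon$, and let $\bar\psi$ be constant on $X$, equal to $P\psi$ at that vertex. The component has degree at least $d/2$ and order at most $C_1d$, so its diameter is at most $6C_1$. Hence
\begin{equation}\label{eq:bar}
(P\psi(x)-\bar\psi(x))^2\le36C_1^2\rho_iE_X(\psi)/k\quad\text{for }x\in X .
\end{equation}
It follows that $\|\psi-\bar\psi\|_2^2=O(1/d+C_1^3\rho_i)\tE_\Upsilon(\psi)$. By the choice of $\rho_i$ and $d_0$,
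$$\tE_F(\bar\psi)\le2\tE_F(\psi)+4h\|\psi-\bar\psi\|_2^2\le2\cE'(\psi).$$

Let $n=|V(\G)|$. Contracting the components of $\tilde\Upsilon$ turns $\tilde F$ into a connected multigraph with at most $4n/d$ vertices, so its resistances add up to at most $4n/d$. Each edge orbit of $\tilde F$ under $\Aut(\G)$ and the sign swap has at least $n$ edges, all of the same resistance. So each resistance is at most $4/d$. Thus, for $xy\in\tilde F$,
$$(\bar\psi(x)-\bar\psi(y))^2\le8\,\cE'(\psi)/d\le16p\,\cE'(\psi)/d' .$$
Together with (\ref{eq:bar}), this gives (L2) with $\lambda=100p$. By Theorem~\ref{the:light}, the graph $\G'$ has a $1$-factorization, and therefore so does $\G$.
\end{proof}

\begin{corollary}
A connected vertex-transitive graph $\G$ of even order and sufficiently large degree $d$ has a $1$-factorization in each of the following cases:
\begin{itemize}
\item[(a)] $\G$ is edge-transitive, or $\Aut(\G)$ is primitive;
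\item[(b)] $\G$ has no $4$-cycles;
\item[(c)] the order of $\G$ is a power of $2$;
\item[(d)] $\G=\Cay(G;S)$, and no subgroup of odd order contains all but at most $C$ elements of $S$. This holds, for instance, if $S$ has more than $C$ elements of even order.
\end{itemize}
\end{corollary}

\begin{proof}
Suppose that the blocks of Theorem~\ref{the:main} exist. Each has more than $d-C$ vertices, and there are at least two of them because the order of $\G$ is even. So there are edges both inside blocks and between them. This rules out (a) and (c). A graph of degree $k\ge d/2$ without $4$-cycles has more than $k(k-1)>Cd$ vertices, which rules out (b). In a Cayley graph, the block containing the identity is a subgroup, which rules out (d).
\end{proof}

We conclude by showing that the exceptional case is needed. The graphs below are complete truncations of multigraphs, which Bryant and Dean \cite{BD} used to refute the existence of Hamilton decompositions. The parity argument is the classical one for multiples of the Petersen graph (compare \cite{Mer}), and we claim no novelty for the example.

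\begin{example}\label{ex:pet}
Let $m$ be odd, and replace each edge of the Petersen graph by $m$ parallel edges. Let $\G$ be the generalized truncation of this multigraph by $K_{3m}$. That is, each vertex is replaced by a copy of $K_{3m}$, whose vertices take over one incident edge each. The multigraph is arc-transitive, so $\G$ is vertex-transitive. It is connected, of degree $3m$ and order $30m$.

Each inserted clique has odd order and is left by exactly $3m$ edges. Every matching in a $1$-factorization of $\G$ would therefore use exactly one of these edges, and would induce one of the six perfect matchings of the Petersen graph. Let $m_i$ be the number of times the $i$th one is induced. Any two of the six have a common edge that lies in none of the other four. So $m_i+m_j=m$ for all $i\ne j$, which forces $m_i=m/2$. Hence $\G$ has no $1$-factorization. \hfill$\blacktriangle$
\end{example}

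\begin{problem}
Are the graphs of Example~\ref{ex:pet} the only connected vertex-transitive graphs of even order and sufficiently large degree that have no $1$-factorization?
\end{problem}

\end{document}
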